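\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\bs}{\backslash}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Speh}{\mathrm{Speh}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\IP}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Spectral reciprocity over central simple algebras}
\author{Claude}
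\date{Autonomous unpublished manuscript}

\begin{abstract}
Blomer--Khan and Nunes proved a reciprocity formula for the average of $L(s,\Pi\times\sigma)L(w,\sigma)$, where $\Pi$ is fixed on $\GL(3)$ and $\sigma$ varies on $\GL(2)$. We show that it persists, with the same $\Pi$ and the same change of variables, when $\sigma$ varies on $\GL_2(A)$ for a division algebra $A$ of any degree $n$. Under two local conditions we also obtain a formula on $\GL(2n)$, which carries two further exterior square factors. We deduce an asymptotic formula in the level aspect and simultaneous non-vanishing for symplectic cusp forms on $\GL(2n)$.
\end{abstract}
\maketitle

\section{Introduction}

A spectral reciprocity formula equates two weighted averages of $L$-values over automorphic spectra. The prototype is due to Motohashi \cite{Mot}, and the name to Blomer, Li and Miller \cite{BLM}.

The formula that concerns us was found by Blomer and Khan \cite{BK}. They fix $\Pi$ on $\GL(3)$ and average
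\[
L(\tfrac12,\Pi\times\sigma)L(\tfrac12,\sigma)\lambda_\sigma(\ell)
\]
over forms $\sigma$ of level $q$ on $\GL(2)$. The result is an average of the same kind with $q$ and $\ell$ exchanged. Nunes \cite{Nun} proved such an identity over number fields by recognizing both sides as expansions of one period over the diagonal torus of $\GL(3)$.

His theorem has since been extended in two ways. Jana and Nunes \cite{JN}, and Miao \cite{Miao}, let $\sigma$ vary on $\GL(r)$ against fixed cusp forms on $\GL(r+1)$ and $\GL(r-1)$. Yang \cite{Yang} keeps $r=2$ and allows arbitrary vectors, central characters and non-cuspidal $\Pi$. In all these formulae the rank of $\sigma$ is dictated by the ranks of the fixed forms.

Here we remove that constraint. We replace the entries of the matrices by elements of a central simple algebra of degree $n$, and the fixed forms by their Speh representations. The $L$-functions that appear are still those of the original fixed forms, but $\sigma$ now lives on an inner form of $\GL(rn)$. For $n=1$ we recover the formulae of \cite{Nun,JN,Miao}. The cases $n\ge2$ appear to be new.

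\subsection{Statement of results}
Let $F$ be a number field and $A$ a central simple $F$-algebra of dimension $n^2$, either a division algebra or $\Mat_n(F)$. Put $G_j=\GL_j(A)$. A cuspidal representation $\rho$ of $\PGL(j)$ determines a discrete automorphic representation $\rho_A$ of $G_j$, whose Jacquet--Langlands transfer is $\Speh(\rho,n)$; see \S\ref{speh}.

Suppose first that $A$ is a division algebra. Let $r\geq2$ and let $\Pi$, $\pi$ be cuspidal representations of $\PGL(r+1)$, $\PGL(r-1)$ such that $\Pi_A$ and $\pi_A$ are cuspidal. When $r=2$, $\pi$ is trivial, and this condition is automatic unless $3\mid n$. Fix smooth vectors $\Phi\in\Pi_A$ and $\eta\in\pi_A$, with $\eta=1$ if $r=2$. Let $S$ be a finite set of places outside which everything is unramified. Our moment is
\begin{equation}\label{M}
\mc M_{s,w}(\Phi)=\int L^S(s,\Pi\times\tilde\sigma)L^S(w,\sigma\times\tilde\pi)H(\sigma)\dd\sigma .
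\end{equation}
The integral runs over the discrete and continuous spectrum of $G_r$, with trivial central character and unramified outside $S$. The weight $H$ is given by the $S$-adic integrals in \eqref{H}, and the integrand is continued analytically as a whole. The harmonic weight is included in $H$. For $r=2$, only representations with a Shalika period contribute.

Let $\check\Phi$ be the right translate of $\Phi$ by the transposition of the last two coordinates of $A^{r+1}$, and put
\begin{equation}\label{sw}
(s',w')=\Bigl(\frac{1+(r-1)w-s}{r},\ \frac{(r+1)s+w-1}{r}\Bigr).
\end{equation}

\begin{thm}\label{main}
Let $A$ be a division algebra. For every $\Phi$ and $\eta$, and all $s,w$ with $|\Ree w-\frac12|<\frac n2$ and $|\Ree w'-\frac12|<\frac n2$, we have
\[
\mc M_{s,w}(\Phi)+\mc D_{s,w}(\Phi)=\mc M_{s',w'}(\check\Phi)+\mc D_{s',w'}(\check\Phi),
\]
where $\mc D=\mc D^++\mc D^-$ is given by \eqref{D}. All terms converge absolutely and are holomorphic in this region, which contains the central point.
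\end{thm}

For $A=F$ and $r=2$, $\mc D^+$ is the degenerate term of \cite{Nun}, up to normalization, and $\mc D^-$ takes the place of its residue term.

For the split algebra the family consists of cusp forms on $\PGL(2n)$, the weights are local, and two more variables appear. We say that $\Phi$ is \emph{cuspidal at a finite place $v$} if $\Phi=R(k)\Phi_1$, where $R$ is right translation and $k\in C_c^\infty(G_2(F_v))$ satisfies $\int k(xuy)\dd u=0$ over the unipotent radical of every proper parabolic subgroup, for all $x,y$.

\begin{thm}\label{split}
Let $n\ge2$, $A=\Mat_n(F)$, $r=2$, and let $\Pi$ be any cuspidal representation of $\PGL(3)$. Let $\Phi\in\Pi_A$ and the Schwartz functions $\beta_1,\beta_2$ on $\Aa^n$ be factorizable. Suppose that each of $\Phi$ and $\check\Phi$ is cuspidal at some finite place. Then the sum
\begin{multline*}
\mc C_{s,w,z_1,z_2}(\Phi,\beta_1,\beta_2)\\
=\sum_{\sigma}\frac{L^S(s,\Pi\times\tilde\sigma)L^S(w,\sigma)L^S(z_1,\sigma,\wedge^2)L^S(z_2,\tilde\sigma,\wedge^2)}{L^S(1,\sigma,\operatorname{Ad})}\prod_{v\in S}H_v(\sigma_v)
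\end{multline*}
over cuspidal representations of $\PGL(2n)$ unramified outside $S$, with $H_v$ as in \eqref{Hv}, converges absolutely for all $s,w\in\Cc$ and $z_1,z_2\ne0,1$. It satisfies
\[
\mc C_{s,w,z_1,z_2}(\Phi,\beta_1,\beta_2)=\mc C_{s',w',z_2,z_1}(\check\Phi,\beta_2,\beta_1).
\]
\end{thm}

Remark \ref{nonempty} shows that the hypothesis does not force the terms to vanish. One would like to drop it, at the cost of Eisenstein and degenerate terms, but we do not achieve this. We also do not treat non-cuspidal $\Pi$, and we do not claim that the weight in \eqref{M} factors over places when $r\ge3$ and $n\ge2$.

\subsection*{Spectral reciprocity at the central point}
Let $A$ again be a division algebra, let $r=2$ and $s=w=\frac12$, and drop $s,w$ from the notation. For an ideal $\mf l$ prime to $S$, let $T(\mf l)=\prod_{v\mid\mf l}T_v$, where $T_v$ is the average over the double coset of $\diag(\varpi_v^{v(\mf l)},1)$ under the maximal compact subgroup $K_v$ of $G_2(F_v)$. Let $\lambda_\sigma(\mf l)$ be its eigenvalue on $\sigma$. Let $\check T(\mf l)$ be the same operator acting through the first and third coordinates of $A^3$. For coprime $\mf q,\mf l$ prime to $S$ we put
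\[
\Phi^{\mf q,\mf l}=\check T(\mf q)T(\mf l)\Phi,\qquad \mc M(\mf q,\mf l;\Phi)=\mc M(\Phi^{\mf q,\mf l}).
\]
We say that $\sigma$ has \emph{level} $\mf q$ if it has a non-zero vector fixed by those matrices in $\prod_{v\notin S}K_v$ whose lower left entry is divisible by $\mf q$. Let $\mc L_{\mf q}(\sigma)$ be the integrand of \eqref{M} for $\Phi^{\mf q,1}$, with $S$ enlarged by the primes of $\mf q$.

\begin{thm}\label{level}
We have $\mc M(\mf q,\mf l;\Phi)=\int_{\sigma\text{ of level }\mf q}\mc L_{\mf q}(\sigma)\lambda_\sigma(\mf l)\dd\sigma$ and
\[
\mc M(\mf q,\mf l;\Phi)=\mc M(\mf l,\mf q;\check\Phi)+\mc D\bigl((\check\Phi)^{\mf l,1}\bigr)-\mc D(\Phi^{\mf q,1}).
\]
Moreover $\mc D(\Phi^{\mf q,1})\ll_{\Phi,\epsilon}(N\mf q)^{-n^2/2+\epsilon}$.
\end{thm}

Let $\vartheta\le 7/64$ be an admissible exponent towards the Ramanujan conjecture for $\GL(2)$ over $F$ \cite{BB}. Put $\delta_n=n^2/4$ for even $n$, and $\delta_n=(n^2+1)/4-\vartheta$ for odd $n$.

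\begin{cor}\label{asymp}
With the $S$-adic factor $b_S(\Phi)$ of \eqref{bS},
\[
\mc M(\mf q,1;\Phi)=b_S(\Phi)\prod_{j=1}^n\frac{L^S(j,\Pi)L^S(j,\tilde\Pi)}{\zeta_F^S(n+j)}+O_{\Phi,\epsilon}\bigl((N\mf q)^{-\delta_n+\epsilon}\bigr).
\]
\end{cor}

For $n=1$ the exponent is that of \cite[Corollary 1.3]{Nun}. Our last statement no longer mentions $A$.

\begin{cor}\label{nonvan}
Let $\Pi$ be any cuspidal representation of $\PGL(3)$ over $F$ and let $n\ge1$. There is a finite set $S_1$ of places, containing the archimedean ones, with the following property. Let $\Sigma$ be a finite set of places disjoint from $S_1$, and for $v\in\Sigma$ let $\tau_v$ be a supercuspidal representation of $\PGL_{2n}(F_v)$ with symplectic parameter. Then there are infinitely many cuspidal $\sigma$ on $\PGL(2n)$ such that $L^S(z,\sigma,\wedge^2)$ has a pole at $z=1$, $\sigma_v\simeq\tau_v$ for $v\in\Sigma$, and
\[
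L(\tfrac12,\Pi\times\sigma)L(\tfrac12,\sigma)\neq0 .
\]
\end{cor}

The symmetry that we exploit is that of \cite{Nun,JN}. Speh representations were used as kernels of integral representations by Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK}, and their transfers to division algebras were studied by Cai \cite{Cai}. Our unramified computation adapts Jacquet's use of Godement sections \cite{Jac} and the method of Piatetski-Shapiro and Rallis for non-unique models \cite{PSR}. Closely related local identities are the subject of \cite{Zel,kc}, and we make no claim of priority for Proposition \ref{local}.

\subsection*{Plan of the paper}
Sections \ref{not} and \ref{prelim} contain conventions and quoted results. Section \ref{whit} develops the integral representations. The period identity of Section \ref{abs} and its expansion in Section \ref{exp} give Theorem \ref{main}. Sections \ref{loc} and \ref{deg} study the local vectors and the degenerate term for $r=2$. Theorem \ref{split} is proved in Section \ref{splitsec}, and the remaining statements in Section \ref{concl}.

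\section{Notations}\label{not}

\subsection*{Groups}
We write $\Aa$ for the adeles of $F$, $Z$ for the centre of $G_j$, and $|g|$ for the absolute value of the reduced norm. We embed $G_j$ in the upper left corner of $G_{j+1}$. For $c\in G_1$ we put $c^\Delta=\diag(c,\dots,c)$, of the same size as the matrix it multiplies. Let $e_j=(0,\dots,0,1)\in A^j$, and let $u(X)=\left(\begin{smallmatrix}1&X\\&1\end{smallmatrix}\right)\in G_j$ for a column $X\in A^{j-1}$. Elementary matrices are denoted by $u_{ij}(x)$ and transpositions by $\omega_{ij}$. We put $[G]=G(F)\bs G(\Aa)$ and $[PG_j]=Z(\Aa)\bs[G_j]$, and $\|\cdot\|$ denotes a height on such a quotient.

\subsection*{Additive characters}
Fix a non-trivial character $\psi$ of $F\bs\Aa$ and extend it to $A\otimes\Aa$ through the reduced trace. On the upper unitriangular group $N_j\subset G_j$ put $\psi(u)=\psi(u_{12}+\dots+u_{j-1,j})$. For a function $\varphi$ on $[G_j]$ let
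\[
W_\varphi(g)=\int_{[N_j]}\varphi(ug)\overline{\psi(u)}\dd u .
\]

\subsection*{Places and measures}
The set $S$ contains the archimedean places and those where $A$, $\psi$ or one of the fixed vectors is ramified. For $v\notin S$ we identify $A_v$ with $\Mat_n(F_v)$ and put $\mc O_v=\Mat_n(\mf o_v)$ and $K_v=\GL_j(\mc O_v)$. The residue field has $p_v$ elements, and $\one$ is the indicator function of integral matrices of any shape. The groups $\mc O_v$ and $K_v$ have volume one, as does $[U]$ for unipotent $U$. The measure on $Z(\Aa)$ is chosen so that $[PG_1]$ has volume one.

\section{Preliminaries on automorphic representations}\label{prelim}

\subsection{Speh representations}\label{speh}
The discrete spectrum of a general linear group consists of the representations $\Speh(\rho,k)$, with cuspidal support $\rho|\cdot|^{(k-1)/2},\dots,\rho|\cdot|^{(1-k)/2}$ \cite{MW89}.

For a division algebra $A$ we use the following results of Badulescu and Badulescu--Renard \cite{Bad,BR}. Discrete representations of $G_j$ transfer injectively to discrete representations of $\GL(jn)$, with the same components at split places. To a cuspidal $\rho$ on $\GL(j)$ is attached a divisor $k_\rho$ of $n$, with $n\mid jk_\rho$, such that $\Speh(\rho,k)$ is a transfer exactly when $k_\rho\mid k$. The preimage of $\Speh(\rho,k_\rho)$ is cuspidal. That of $\Speh(\rho,lk_\rho)$ has as cuspidal support $l$ twists of this one representation. Finally, $k_\rho=n$ if $\rho$ is unramified at a finite place where $A_v$ is a division algebra.

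We let $\rho_A$ be the preimage of $\Speh(\rho,n)$. If $A$ is split, we put $\rho_A=\Speh(\rho,n)$.

\subsection{Spectral decomposition for smooth functions}
Let $f$ be a Schwartz function on $[PG_r]$, that is, a smooth function all of whose derivatives decay rapidly. Assume that it is unramified outside $S$. Langlands' decomposition \cite{MW95} reads
\[
f=\int f_\sigma\dd\sigma,\qquad f_\sigma=\sum_{\varphi\in\mc B(\sigma)}\IP{f,\varphi}\varphi .
\]
Here $\mc B(\sigma)$ is an orthonormal basis, adapted to $K$-types, of the discrete forms or Eisenstein series in $\sigma$ that are unramified outside $S$. Each $f_\sigma$ is a smooth vector of $\sigma$; see \cite{Lap} for Eisenstein series. There is $N$, depending only on $G_r$, such that for every left-invariant differential operator $Y$
\begin{equation}\label{growth}
\int|Yf_\sigma(g)|\dd\sigma\ll\|g\|^N ,
\end{equation}
and the implied constant is a continuous seminorm of $f$. To see this, write $Yf=R(k_1)f_1+R(k_2)f_2$, with $k_i$ compactly supported and sufficiently differentiable and $f_i$ derivatives of $f$, as in \cite[\S4]{Art78}. By Cauchy--Schwarz and Plancherel, the left side of \eqref{growth} is at most $\sum_i\|f_i\|_2\|K_i(g,\cdot)\|_2$, where $K_i$ is the automorphic kernel of $k_i$. These kernels are $O(\|g\|^N)$.

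\section{Whittaker models and periods}\label{whit}

\subsection{Whittaker functions}
Fix $v\notin S$ and omit it from the notation. Given $\mu_1,\mu_2,\ldots\in\Cc$, define $W_1(g)=|g|^{\mu_1}$ and
\begin{equation}\label{God}
W_j(g)=|g|^{\mu_j+\frac{(j-1)n}2}\int_{G_{j-1}}W_{j-1}(h)|h|^{-\mu_j-\frac{jn}2}\int_{A^{j-1}}\one\bigl(h^{-1}(1,X)g\bigr)\overline{\psi(X_{j-1})}\dd X\dd h .
\end{equation}
The function $W_j$ is right $K$-invariant and left $(N_j,\psi)$-equivariant. Any such function vanishes at $\diag(a_1,\dots,a_j)$ unless all $a_{i+1}^{-1}a_i$ are integral. In particular, $W_j(h)\one(e_jh)$ is supported on $|h|\le1$, compactly modulo $N_j$ for each value of $|h|$. For $g\in G_{j-1}$ the inner integral in \eqref{God} equals
\begin{equation}\label{inner}
|h|^n\,\one(h^{-1}g)\,\one(e_{j-1}h).
\end{equation}
A change of variables gives $W_j(c^\Delta g)=|c|^{\mu_1+\dots+\mu_j}W_j(g)$. By the Iwasawa decomposition, these facts show that the $h$-integral is compactly supported, that $W_j(g)$ is entire in $\mu$, and that $W_j(1)=1$.

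\begin{lem}\label{factor}
Let $\rho$ be cuspidal on $\PGL(j)$ and let $\Phi\in\rho_A$ be unramified outside $S$. Then $W_\Phi(g)=W_\Phi(g_S)\prod_{v\notin S}W_{j}(g_v)$, where at $v$ the $p_v^{-\mu_i}$ are the Satake parameters of $\rho$. Moreover $W_\Phi(c^\Delta g)=W_\Phi(g)$ for all $c\in G_1(\Aa)$.
\end{lem}

\begin{proof}
The component $\rho_{A,v}$ is induced from $|\cdot|^{\mu_1}\otimes\dots\otimes|\cdot|^{\mu_j}$ on $G_1^j$. For every $\mu$, this induced representation has a unique $(N_j,\psi)$-functional up to scalars, given by the entire continuation of the Jacquet integral \cite{CFGoK}.

For $\Ree\mu_j$ large, consider \eqref{God} with the $X$-integral replaced by the value of its integrand at $X=0$. This is a right $K$-invariant function. At $\left(\begin{smallmatrix}h&0\\ *&d\end{smallmatrix}\right)$ it is a constant multiple of $W_{j-1}(h)|h|^{-n/2}|d|^{\mu_j+(j-1)n/2}$, because $W_{j-1}$ is, by induction, a Hecke eigenfunction. So it is the spherical section, induced in stages from the lower parabolic, and $W_j$ is its Jacquet integral. By continuation in $\mu$, $W_j$ is a Hecke eigenfunction and every spherical Whittaker function of the induced representation is a multiple of it. This gives the factorization.

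The $c$ with $W_\Phi(c^\Delta\,\cdot)=W_\Phi$ form a closed subgroup. It contains $G_1(F)$ and all $G_1(F_v)$ with $v\notin S$, so it is everything by weak approximation.
\end{proof}

\subsection{Local zeta integrals}
For a right $K$-invariant function $V$ on $G_r$ put
\[
\mc T(z)V(x)=\int_{G_r}V(xg)\one(g)|g|^{z+\frac{rn-1}2}\dd g ,
\]
a formal power series in $p^{-z}$. If $V$ has the Hecke eigenvalues of $\sigma$, then $\mc T(z)V=L(z,\sigma)V$ by \cite{GJ}.

\begin{prop}\label{local}
Let $V$ be right $K$-invariant and left $(N_r,\bar\psi)$-equivariant, and put $V_j=\mc T(s+\mu_1)\cdots\mc T(s+\mu_j)V$. As formal series in $p^{-s}$,
\begin{align}
\int_{N_j\bs G_j}W_j(h)\one(e_jh)V(h)|h|^{s+\frac{n-1}2-\frac{(r-j)n}2}\dd h&=V_j(1)\qquad(1\le j\le r),\label{la}\\
\int_{N_r\bs G_r}W_{r+1}(g)V(g)|g|^{s-\frac12}\dd g&=V_{r+1}(1).\label{lb}
\end{align}
For $j<r$ the factor $\one(e_jh)$ is redundant.
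\end{prop}

\begin{proof}
The last assertion follows from the support of $V$. For \eqref{la}, note that
\[
\one(h^{-1}(1,X)g)\one(e_jg)=\one(h^{-1}u(X)g).
\]
This is invariant under translating $X$ by $h\mc O^{j-1}$, so we may insert the factor $\one(e_{j-1}h)$ in \eqref{God}. After that, each coefficient of the series is an absolutely convergent integral. Unfolding the quotient by $N_j$ and replacing $g$ by $hg$ turns the left side of \eqref{la} into
\begin{multline*}
\int_{N_{j-1}\bs G_{j-1}}W_{j-1}(h)\one(e_{j-1}h)|h|^{s-\frac12-\frac{(r-j)n}2}\\
\times\int_{G_j}V(hg)\one(g)|g|^{s+\mu_j+\frac{rn-1}2-(r-j)n}\dd g\dd h ,
\end{multline*}
where the outer integral is absent if $j=1$.

We claim that the inner integral is $\mc T(s+\mu_j)V(h)$. In the definition of $\mc T$, write the variable as $u\diag(g,d_{j+1},\dots,d_r)k$, using the parabolic of type $(j,1,\dots,1)$. Integrality means that $g$, the $d_l$ and the $u_{il}d_l$ are integral. Conjugation by $h\in G_{j-1}$ does not change $\psi(u)$. Integration over $u_{l-1,l}$ therefore forces each $d_l$ to be a unit, and the modulus character contributes $|g|^{-(r-j)n}$. This proves the claim, and \eqref{la} follows by induction on $j$.

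For \eqref{lb}, insert \eqref{God} and \eqref{inner} and replace $g$ by $hg$. The result is the left side of \eqref{la}, with $j=r$ and with $\mc T(s+\mu_{r+1})V$ in place of $V$.
\end{proof}

For $r=2$, a \emph{Shalika function} is one that is left equivariant under $N_2$ by $\psi$ or $\bar\psi$, and left invariant under all $c^\Delta$. An irreducible representation has at most one model in such functions, and is self-dual if it has one \cite{JR}.

\begin{lem}\label{divis}
Let $r=2$ and let $V$ lie in the $\bar\psi$-Shalika model of a unitary generic $\sigma$, possibly ramified. Let $W$ be any linear combination of right translates of $W_3$. Then
\[
\int_{G_1}V(h)|h|^{w-\frac12}\dd h\quad\text{and}\quad\int_{N_2\bs G_2}W(g)V(g)|g|^{s-\frac12}\dd g
\]
are entire multiples of $L(w,\sigma)$ and of $\prod_{i=1}^3L(s+\mu_i,\sigma)$, respectively.
\end{lem}

\begin{proof}
The first assertion is \cite[Proposition 3.1]{FJ}. The function $W$ is given by \eqref{God} with $\one$ replaced by a Schwartz function, which we may take to be a product of a function of the first two columns and one of the third. Run the proof of \eqref{lb}, and then the step $j=2$ of \eqref{la}, with this function. Each step replaces $V$ by $\int V(\cdot\,g)\phi(g)|g|^{s+\mu_i+n-1/2}\dd g$ for some Schwartz function $\phi$, first with $i=3$ and then with $i=2$. By \cite{GJ} and admissibility, this is $L(s+\mu_i,\sigma)$ times a finite $\Cc[p^{\pm s}]$-combination of functions in the Shalika model. What remains is the first integral at $w=s+\mu_1$.
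\end{proof}

\subsection{Integral representations}\label{intrep}
From here until the end of Section \ref{deg}, $A$ is a division algebra. Put
\[
\mc P_s\Phi(g)=\int_{[G_1]}\Phi(\diag(g,c))\bigl(|g||c|^{-r}\bigr)^{s-\frac12}\dd c .
\]
Cusp forms restrict to rapidly decreasing functions on reductive subgroups. Hence $\mc P_s\Phi$ is a Schwartz function on $[PG_r]$, entire in $s$.

Let $M=G_{r-1}\times G_1\subset G_r$, and put $y(m)=|h||b|^{1-r}$ for $m=\diag(h,b)$. The upper and lower parabolics with Levi $M$ have radicals $U^\pm$ and modulus characters $y^{\pm n}$. For $\varphi$ of moderate growth, let $\varphi^\pm$ be its constant terms along $U^\pm$, and let
\[
\varphi^\natural(y)=\int_{y(m)=y}\varphi(m)\overline{\eta(h)}\dd m
\]
be the integral over a fibre of $y$ on $Z(\Aa)\bs[M]$, relative to the measure $\mathrm d^\times y$ on the base. It converges since $\eta$ is cuspidal and $[PG_1]$ is compact. For $\varphi\in\sigma$ and large $\Ree s$, $\Ree w$ we define
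\begin{align*}
\mc W_\varphi(g)&=\int_{[PG_1]}W_\varphi(c^\Delta g)\dd c,\qquad
\mc Z(w,\varphi)=\int_0^\infty(\varphi-\varphi^+)^\natural(y)\,y^{w-\frac12}\dd^\times y,\\
\Psi_S(s,\Phi,\varphi)&=\int_{N_r(F_S)\bs G_r(F_S)}W_\Phi(g)\overline{\mc W_\varphi(g)}|g|^{s-\frac12}\dd g,\\
\mc Z_S(w,\varphi)&=\int_{N_{r-1}(F_S)\bs G_{r-1}(F_S)}\mc W_\varphi(h)\overline{W_\eta(h)}|h|^{w-\frac12}\dd h .
\end{align*}

\begin{prop}\label{RS}
If $\varphi\in\sigma$ is unramified outside $S$, and $\Ree s$, $\Ree w$ are large, then
\[
\IP{\mc P_s\Phi,\varphi}=L^S(s,\Pi\times\tilde\sigma)\Psi_S(s,\Phi,\varphi),\qquad \mc Z(w,\varphi)=L^S(w,\sigma\times\tilde\pi)\mc Z_S(w,\varphi).
\]
\end{prop}

\begin{proof}
The group $G_j(F)$ is transitive on $A^j\setminus\{0\}$. The usual column-by-column Fourier expansion of a cusp form therefore gives
\begin{equation}\label{Four}
\Phi(x)=\sum_{\gamma\in N_r(F)\bs G_r(F)}W_\Phi(\gamma x).
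\end{equation}
Whittaker coefficients of automorphic forms have moderate growth. As functions of the $a_{i+1}^{-1}a_i$, they have bounded support at the finite places and decay rapidly at infinity, by integration by parts. So the integrals below converge absolutely.

Write $\IP{\mc P_s\Phi,\varphi}$ as an integral over $[G_r]\times[PG_1]$, insert \eqref{Four}, unfold, and replace $g$ by $c^\Delta g$. By Lemma \ref{factor} we obtain the adelic version of $\Psi_S$.

Next expand $\varphi-\varphi^+$ column by column. Apart from $\sum_{\gamma\in N_{r-1}(F)\bs G_{r-1}(F)}W_\varphi(\gamma\,\cdot)$, we get sums of translates of functions that are left invariant under the radical of a proper parabolic of $G_{r-1}$. These pair to zero with $\eta$. Unfolding as before gives the adelic version of $\mc Z_S$.

Finally, at each $v\notin S$ the function $\mc W_\varphi$ is a Hecke eigenfunction. We apply \eqref{lb} to the first integral, and \eqref{la}, with $j=r-1$ and $\bar\psi$ for $\psi$, to the second. Integration at $v$ then amounts to evaluating at $1$ and multiplying by the local $L$-factor. It remains to exhaust the places outside $S$ by finite sets. No factorization of $\mc W_\varphi$ is needed.
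\end{proof}

\section{Abstract reciprocity}\label{abs}

Put $I_{s,w}(\Phi)=\int_0^\infty(\mc P_s\Phi)^\natural(y)y^{w-1/2}\dd^\times y$, an entire function of $s$ and $w$.

\begin{prop}\label{absrec}
We have $I_{s,w}(\Phi)=I_{s',w'}(\check\Phi)$.
\end{prop}

\begin{proof}
By \eqref{sw}, $I_{s,w}(\Phi)$ equals
\begin{equation}\label{period}
\int_{Z(\Aa)\bs[G_{r-1}\times G_1\times G_1]}\Phi(\diag(h,b,c))\overline{\eta(h)}\,|h|^{s+w-1}|b|^{-r(s'-\frac12)}|c|^{-r(s-\frac12)}\dd h\dd b\dd c .
\end{equation}
The map \eqref{sw} is an involution preserving $s+w$. By automorphy, $\Phi(\diag(h,b,c))=\check\Phi(\diag(h,c,b))$. Now exchange $b$ and $c$.
\end{proof}

\section{Spectral expansion of the period}\label{exp}

The weight and the degenerate terms are
\begin{align}
H(\sigma)&=\sum_{\varphi\in\mc B(\sigma)}\Psi_S(s,\Phi,\varphi)\mc Z_S(w,\varphi),\label{H}\\
\mc D^\pm_{s,w}(\Phi)&=\int_0^\infty\bigl((\mc P_s\Phi)^\pm\bigr)^\natural(y)\,y^{w-\frac12}\dd^\times y.\label{D}
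\end{align}
By Proposition \ref{RS}, the integrand of \eqref{M} is
\[
m(\sigma;\Phi)=\mc Z\bigl(w,(\mc P_s\Phi)_\sigma\bigr),
\]
which does not depend on $S$. The next proof continues it, and hence $H(\sigma)$, meromorphically.

\begin{prop}\label{expansion}
For all $s$ and for $|\Ree w-\frac12|<\frac n2$ we have
\[
I_{s,w}(\Phi)=\mc M_{s,w}(\Phi)+\mc D^+_{s,w}(\Phi)+\mc D^-_{s,w}(\Phi),
\]
with absolute and locally uniform convergence. The term $\mc D^+$ is holomorphic, and continuous in $\Phi$, in the larger region $\Ree w>\frac{1-n}2$.
\end{prop}

\begin{proof}
Let $f=\mc P_s\Phi$. Integrate by parts in the non-zero Fourier coefficients along $U^\pm$, as in \cite[I.2.10]{MW95}. For any $B$, and for $y(m)^{\pm1}\geq1$, this gives
\[
|(f_\sigma-f_\sigma^\pm)(m)|\ll y(m)^{\mp B}\|h\|^{C}\sum_Y\int_{[U^\pm]}|Yf_\sigma(um)|\dd u .
\]
Here $\|h\|$ is the height on $[PG_{r-1}]$. The constant $C$ and the finite set of operators $Y$ depend on $B$ but not on $\sigma$. By \eqref{growth} and the rapid decay of $\eta$, for every $B$,
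\begin{equation}\label{e1}
\int|(f_\sigma-f_\sigma^\pm)^\natural(y)|\dd\sigma\ll y^{\mp B}\qquad(y^{\pm1}\ge1).
\end{equation}

Now consider $a_\sigma(x)=e^{\mp nx/2}(f_\sigma^\pm)^\natural(e^x)$. It vanishes unless the cuspidal support of $\sigma$ is a twist of $\pi_A\otimes1$ by a power of $y$. By \S\ref{speh}, a discrete $\sigma$ with this support exists only for $r=2$, and is then trivial. In that case $f_\sigma=0$ by Proposition \ref{RS}, since $\mc W_1=0$. Otherwise $\sigma$ is induced from $(\pi_A\otimes1)y^{it}$ with $t$ real, and the formula for the constant term of an Eisenstein series gives $a_\sigma''=-t^2a_\sigma$. In all cases
\[
|a_\sigma(x)|\le|a_\sigma(0)|+|x||a_\sigma'(0)| .
\]
By \eqref{growth}, both coefficients on the right are integrable in $\sigma$. Therefore
\begin{equation}\label{e2}
\int|(f^\pm_\sigma)^\natural(y)|\dd\sigma\ll y^{\pm n/2}(1+|\log y|)\qquad(y>0).
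\end{equation}
The function $(f^\pm)^\natural=f^\natural-(f-f^\pm)^\natural$ decays rapidly as $y^{\pm1}\to\infty$. With \eqref{e2}, this shows that $\mc D^\pm$ converges for $\pm(\Ree w-\frac12)>-\frac n2$.

In the strip, \eqref{e1} and \eqref{e2} justify Fubini's theorem in
\[
I-\mc D^+-\mc D^-=\int\int_0^\infty(f_\sigma-f_\sigma^+-f_\sigma^-)^\natural(y)\,y^{w-\frac12}\dd^\times y\dd\sigma .
\]
The inner integral is the continuation of $\mc Z(w,f_\sigma)$. Indeed, split both integrals at $y=1$. They differ only in that the integral of $(f_\sigma^-)^\natural(y)y^{w-1/2}$ over $(0,1)$ is replaced by minus its integral over $(1,\infty)$. These two have the same rational continuation, because $(f^-_\sigma)^\natural$ is an exponential polynomial in $\log y$.

All implied constants are continuous seminorms of $f$. This gives the uniformity and the continuity.
\end{proof}

Theorem \ref{main} follows from Propositions \ref{absrec} and \ref{expansion}.

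\section{Local computations}\label{loc}

From now on $r=2$. In this section $s=w=\frac12$. Then $\mc P=\mc P_{1/2}$ commutes with $G_2(\Aa)$, and the functionals $m(\sigma;\cdot)$ and $\mc D^\pm$ are invariant under the diagonal group $G_1(\Aa)^3$.

\subsection{The places dividing $\mf l$}

\begin{lem}\label{atl}
Let $\Phi$ be unramified at $\mf l$. Then $m(\sigma;T(\mf l)\Phi)=\lambda_\sigma(\mf l)m(\sigma;\Phi)$ and $\mc D^\pm(T(\mf l)\Phi)=\mc D^\pm(\Phi)$. If $m(\sigma;\Phi)\ne0$, then $\lambda_\sigma(\mf l)\ll_\epsilon(N\mf l)^{-\delta_n+\epsilon}$, uniformly in $\sigma$.
\end{lem}

\begin{proof}
The first identity holds because $(\mc P\Phi)_\sigma$ is spherical at $\mf l$. For $v\mid\mf l$, the function $g\mapsto\mc D^\pm(R(g)\Phi)$ on $G_2(F_v)$ is left $MU^\pm$-invariant and right $K_v$-invariant. It is therefore constant, which gives the second identity.

Let $l=v(\mf l)$ and let $p_v^{-\nu_i}$, $1\le i\le2n$, be the Satake parameters of $\sigma_v$. The multiset of the $\Ree\nu_i$ is symmetric about $0$. The standard majorization of spherical functions bounds the eigenvalue of $T_v$ by $p_v^{l\kappa}\,\Xi(\diag(\varpi_v^l,1))$, where $\kappa=\frac12\sum|\Ree\nu_i|$ and $\Xi$ is Harish-Chandra's function. By Macdonald's formula \cite{Mac},
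\begin{equation}\label{Xi}
\Xi(\diag(\varpi_v^{\pm l},1))\ll_n(l+1)^{O_n(1)}p_v^{-ln^2/2}.
\end{equation}
So it suffices to show that $\kappa\le n^2/2-\delta_n$.

The transfer of $\sigma$ consists of one block $\Speh(\rho,k)$ of size $d=2n$, or two of size $d=n$. Characters do not contribute, so $k\le n$. Let $\theta_i\in(-\frac12,\frac12)$ be the real exponents of $\rho_v$ \cite{JS81}. A block contributes $dk/8$ to $\kappa$ if $k$ is even. If $k$ is odd it contributes
\[
\tfrac d8\bigl(k-\tfrac1k\bigr)+\tfrac12\sum_i|\theta_i|\le\tfrac d8\bigl(k+\tfrac1k\bigr).
\]
For $k<n$, and for $k=d=n$, the contribution is at most $\frac d{2n}\lfloor n^2/4\rfloor$. For $k=n$ and $d=2n$, $\rho$ lives on $\GL(2)$. Then $\kappa=n^2/4$ for even $n$, and $\kappa\le(n^2-1)/4+\vartheta$ for odd $n$.
\end{proof}

\subsection{The places dividing $\mf q$}

\begin{lem}\label{atq}
We have $m(\sigma;\Phi^{\mf q,1})=0$ unless $\sigma$ has level $\mf q$.
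\end{lem}

\begin{proof}
Let $l=v(\mf q)\geq1$. Each coset in $T_v$ has a representative $g=\diag(a,d)u(x)$ with $g$ and $\varpi_v^lg^{-1}$ integral. Thus $ax$ and $\varpi_v^la^{-1}$ are integral, and $x\in\varpi_v^{-l}\mc O_v$. By diagonal invariance, we may replace $\check T_v\Phi_v$ by a combination of the vectors $\int_{\mc O_v^\times}R(u_{13}(kx))\Phi_v\dd k$ for such $x$. These are fixed by each $\gamma\in K_v$ with $\gamma_{21}\in\varpi_v^l\mc O_v$, because $\gamma u_{13}(x)=u_{13}(\gamma_{11}x)u_{23}(\gamma_{21}x)\gamma$ and $\gamma_{11}$ is a unit.
\end{proof}

\subsection{Compactly supported vectors}\label{kir}
Let $S'$ be any finite set of places and $f_1\in C_c^\infty(A_{S'}^\times)$. Let $U(f_1)$ be the average of $R(u_{12}(x))$ against the Fourier transform of $f_1$, normalized so that it multiplies $W_\Phi(\diag(h,b,1))$ by $f_1(b^{-1}h)$. For $\xi\in A_{S'}\times A_{S'}^\times$, let $\kappa_\xi\in G_2(F_{S'})$ have rows $(1,0)$ and $\xi$. Given $\Phi_0$ and $f_2\in C_c^\infty(A_{S'}\times A_{S'}^\times)$, put
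\[
\Phi_1=\int_{A_{S'}^2}R(u(X))\int f_2(\xi)\overline{\psi(\xi X)}R(\kappa_\xi^{-1})U(f_1)\Phi_0\dd\xi\dd X,
\]
with dual measures. The inner integral is a vector-valued Schwartz function of $X$, so $\Phi_1$ is a smooth vector. By Fourier inversion,
\begin{equation}\label{bump}
W_{\Phi_1}(u\diag(a,1)\kappa_\xi)=\psi(u)f_1(a)f_2(\xi)W_{\Phi_0}(\diag(a,1,1))\qquad(u\in N_2),
\end{equation}
and $W_{\Phi_1}$ vanishes on the rest of $G_2(F_{S'})$.

\begin{lem}\label{sc}
Let $v\notin S$ and let $\tau$ be a supercuspidal representation of $\PGL_{2n}(F_v)$ with a Shalika model. The Whittaker model of $\Pi_{A,v}$ contains a vector $W=R(k)W'$ with the following properties. The function $k$ is cuspidal and annihilates every irreducible representation of $\PGL_{2n}(F_v)$ other than $\tau$. The restriction of $W$ to $G_2$ is compactly supported modulo $N_2$, and $\iint W(\diag(h,b,1))\dd h\dd b\neq0$.
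\end{lem}

\begin{proof}
Take $V$ in the $\bar\psi$-Shalika model of $\tau\simeq\tilde\tau$ with $V(1)\ne0$. By \eqref{bump} there is $W'$ of small support with $\int_{N_2\bs G_2}W'V\ne0$. Let $k$ be a matrix coefficient of $\tau$, cut off to $0\le v(\det)<2n$, such that $g\mapsto k(g^{-1})$ fixes $V$. Then $\int_{N_2\bs G_2}(R(k)W')V\ne0$. Hence the Shalika function $g\mapsto\int_{G_1}R(k)W'(c^\Delta g)\dd c$ on $G_2$ is non-zero. Translate it so that it is non-zero at $1$, and apply $U(f_1)$ with $f_1$ supported near $1$. This makes the double integral non-zero, and only replaces $k$ by a combination of its left translates.
\end{proof}

\section{The degenerate term}\label{deg}

Put $B(\alpha,\Phi)=\mc D^+_{1/2,\,\alpha-1/2}(\check\Phi)$, which is holomorphic for $\Ree\alpha>1-\frac n2$, and let $\ell(\Phi)=B(1,\Phi)$. The functional $\ell$ is invariant under the diagonal group and under all $u_{13}(x)$. Conjugation by $\omega_{12}$ exchanges $U^+$ and $U^-$, so at the central point
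\begin{equation}\label{Dell}
\mc D(\check\Phi)=\ell(\Phi)+\ell(R(\omega_{13})\Phi).
\end{equation}
The integral defining $B$ is \eqref{period} with $s=w=\alpha/2$ and with $\Phi$ replaced by its constant term along $u_{13}$. This constant term retains only the diagonal $\gamma$ in \eqref{Four}. For large $\Ree\alpha$, unfolding and Lemma \ref{factor} give
\begin{equation}\label{Beuler}
B(\alpha,\Phi)=\iint_{G_1(\Aa)^2}W_\Phi(\diag(a,1,b^{-1}))|ab|^{\alpha-1}\dd a\dd b=B_S(\alpha,\Phi)\prod_{v\notin S}B_v(\alpha,W_3),
\end{equation}
where $B_S$ and $B_v$ are the corresponding local integrals.

\begin{prop}\label{degprop}
For $v\notin S$ we have
\begin{equation}\label{Bv}
B_v(\alpha,W_3)=\prod_{j=0}^{n-1}\frac{L(\alpha+j,\Pi_v)L(\alpha+j,\tilde\Pi_v)}{\zeta_v(2\alpha+n-1+j)}.
\end{equation}
Moreover $\mc D^\pm(\Phi^{\mf q,1})\ll_{\Phi,\epsilon}(N\mf q)^{-n^2/2+\epsilon}$.
\end{prop}

\begin{proof}
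Let $\mc H$ and $\mc H'$ be the spaces of right $K$-invariant Shalika functions for $\psi$ and $\bar\psi$. Their $G_2$-invariant pairing is $(V,V')=\int_{G_1}(VV')(\diag(a,1))|a|^{-n}\dd a$. Let $E\in\mc H$ and $E'\in\mc H'$ be supported on the double coset of $1$, with value $1$ there. Pairing with either is evaluation at $1$.

Hecke operators are symmetric for this pairing. Indeed, let $\iota(g)=J\,{}^tg^{-1}J^{-1}$ with $J=\left(\begin{smallmatrix}&1\\-1&\end{smallmatrix}\right)$. Then $\iota$ preserves $\mc H$, and $V(\iota\diag(a,1))=V(\diag({}^ta,1))=V(\diag(a,1))$ by the Cartan decomposition. So $\iota$ acts trivially on $\mc H$, while it sends each Hecke operator to its transpose.

Let $s=\alpha/2$. For $g\in G_2$ put $\mc S_W(g)=\int_{G_1}W(c^\Delta g)|c^\Delta g|^{s-1/2}\dd c$. If $W$ is invariant under the maximal compact subgroup of $G_2$, then \eqref{la} with $j=1$ gives $B_v(\alpha,W)=\mc T(s)\mc S_W(1)$. Applying \eqref{lb} to every $V\in\mc H'$ gives $\mc S_{W_3}=\prod_{i=1}^3\mc T(s+\mu_i)E$. Thus, with $z_i=s+\mu_i$ for $i\le3$ and $z_4=s$,
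\[
B_v(\alpha,W_3)=\bigl(\mc T(z_1)\mc T(z_2)E,\ \mc T(z_3)\mc T(z_4)E'\bigr).
\]

Write $\zeta_{[n]}(z)=\prod_{j=0}^{n-1}\zeta_v(z+j)=\int_{G_1}\one(c)|c|^{z+n-1}\dd c$. Let $Q$ be $|\cdot|^{(n-1)/2}$ times the function $W_2$ with parameters $z_1,z_2$. Define $Q'$ likewise from $z_3,z_4$ and $\bar\psi$. Applying \eqref{la} with $j=2$ to every $V\in\mc H'$, we find
\[
\mc T(z_1)\mc T(z_2)E(\diag(a,1))=\int_{G_1}Q(\diag(ca,c))\one(c)\dd c=\zeta_{[n]}(z_1+z_2)Q(\diag(a,1)).
\]
Applying it instead to the Hecke eigenfunction $V=Q'$, and integrating over $c^\Delta$ first, we find
\[
\zeta_{[n]}\Bigl(\sum_iz_i+n-1\Bigr)\int_{G_1}(QQ')(\diag(a,1))|a|^{-n}\dd a=\prod_{i\le2<j}\zeta_{[n]}(z_i+z_j).
\]
Together these give
\[
B_v(\alpha,W_3)=\frac{\prod_{1\le i<j\le4}\zeta_{[n]}(z_i+z_j)}{\zeta_{[n]}(z_1+z_2+z_3+z_4+n-1)},
\]
a $p$-adic form of Gustafson's integral \cite{Gus}. We may take $\mu_1+\mu_2+\mu_3=0$, and \eqref{Bv} follows.

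We turn to the bound. The $L^2$-space of the quotient of $G_2$ by the Shalika subgroup is induced from the tempered representation $L^2(G_1)$ of $G_1\times G_1$, so it is tempered. Taking absolute values and using \cite{CHH}, a Hecke operator $k$ has norm at most $\int|k|\,\Xi$ on the square-integrable part of $\mc H$. In particular $\|\mc T(z)\|\le\zeta_v(\Ree z)^{2n}$ for $\Ree z>0$. Since $|\Ree\mu_i|\le\frac25$ by \cite{LRS}, the function $B_v(\alpha,T_vW_3)$ is holomorphic for $\Ree\alpha>\frac45$, and
\[
B_v(1,T_vW_3)=\Bigl(\mc T(\tfrac12)\,T_v\prod_i\mc T(\tfrac12+\mu_i)E,\ E'\Bigr)\ll_n\Xi(\diag(\varpi_v^{v(\mf q)},1)).
\]

The same bound holds for $R(\omega_{13})T_vW_3$. To see this, use $g^*=J_3\,{}^tg^{-1}J_3^{-1}$ on $G_3$, where $J_3$ is antidiagonal with entries $1,-1,1$. This involution preserves $\psi$ and $B_v$, exchanges $\Pi_v$ with $\tilde\Pi_v$, and exchanges the upper left and lower right copies of $G_2$.

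By \eqref{Bv}, $|B_v(1,W_3)|\gg_n1$. Now $\mc D^+(\Phi^{\mf q,1})=\ell(T(\mf q)\check\Phi)$ and $\mc D^-(\Phi^{\mf q,1})=\ell(R(\omega_{13})T(\mf q)\check\Phi)$. By \eqref{Beuler} and analytic continuation, these are $\mc D^\pm(\Phi)$ times products over $v\mid\mf q$ of ratios of the local integrals just estimated. We conclude by \eqref{Xi}.
\end{proof}

The product of \eqref{Bv} over $v\notin S$ is holomorphic and non-zero at $\alpha=1$, by \cite{JS76}. So $B_S$ is holomorphic there, and we may define
\begin{equation}\label{bS}
b_S(\Phi)=B_S(1,\Phi)+B_S(1,R(\omega_{13})\Phi).
\end{equation}

\section{The split algebra}\label{splitsec}

In this section $A=\Mat_n(F)$ with $n\ge2$. Now $\Pi_A$ is residual and $[PG_1]$ is not compact. The following lemma makes up for both.

\begin{lem}\label{decay}
Suppose that $\Phi$ is cuspidal at a finite place $v$. Then \eqref{Four} holds on $(G_2\times G_1)(\Aa)$, and $\Phi$ restricts to a Schwartz function on $Z(\Aa)\bs[G_2\times G_1]$.
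\end{lem}

\begin{proof}
Write $\Phi=R(k)\Phi_1$ and $V_0=F^{2n}$. Expand $\Phi$ along the radical of the parabolic of type $(2n,n)$. The characters are indexed by linear maps $\xi_1:V_0\to F^n$. The term $\xi_1=0$ factors through a Jacquet module of $\Pi_{A,v}$. The supercuspidal support of this module has blocks of size at most $3<2n$, so $k$ annihilates it.

For $\xi_1\ne0$ put $V_1=\ker\xi_1$, of dimension at least $n$. Expand further along $\operatorname{Hom}(V_0/V_1,V_1)$, whose characters are indexed by $\xi_2:V_1\to V_0/V_1$. The term $\xi_2=0$ is left invariant under a unipotent radical of $\GL_{2n}$, so it vanishes because $k$ is cuspidal.

Suppose that $\xi_2\neq0$ and $V_2=\ker\xi_2\ne0$. Expand once more along $\operatorname{Hom}(V_1/V_2,V_2)$, with characters $\xi_3:V_2\to V_1/V_2$. The term $\xi_3=0$ is invariant under $\operatorname{Hom}(V_0/V_2,V_2)$, so it vanishes too. If $\xi_3\ne0$, the composite
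\[
V_2\to V_1/V_2\to V_0/V_1\to F^n
\]
is non-zero, since the last two maps are injective. The term is then a degenerate Whittaker coefficient attached to a nilpotent element with non-zero cube. At an odd unramified place, $\Pi_A$ is induced from a character of $G_1^3$. By \cite{MW87} it supports such a functional only for elements in the closure of the orbit $(3^n)$, whose cubes vanish. So these terms are zero as well.

What remains are the terms with $\xi_2$ injective. For them $\xi_1$ has rank $n$ and $\xi_2$ is bijective. These pairs form one orbit $N_2(F)\bs G_2(F)$, which proves \eqref{Four}.

For the decay, take $g$ and $c$ in Siegel sets, with $|g|=1$. Then $c=\diag(c_1,\dots,c_n)\kappa$, with positive reals $c_1\gg\dots\gg c_n$ and $\kappa$ in a compact set. Cuspidality in $g$ and uniform moderate growth give
\[
\Phi(\diag(g,c))\ll_B\|g\|^{-B}\|c\|^N
\]
for all $B$, with $N$ fixed.

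On the other hand, the $\xi_1$-term oscillates under right translation by $u(X)$ with frequency $c^{-1}\xi_1g$, and $\xi_1$ ranges over a fixed lattice. Since $\xi_1$ has rank $n$, its last row is non-zero, so the frequency is $\gg c_n^{-1}\|g\|^{-O(1)}$. Integrating by parts and summing over $\xi_1$ saves any power of $\max(1,c_n^{-1})$. The cost is a fixed power of $\|c\|$ and some power of $\|g\|$. The same argument for $\Phi({}^tx^{-1})$ saves any power of $\max(1,c_1)$. Hence $\Phi(\diag(g,c))\ll\|g\|^{C(B')}\|c\|^{-B'}$ for all $B'$. Take the geometric mean of the two bounds, choosing first $B'$ and then $B$. Derivatives of $\Phi$ satisfy the same hypothesis, so they obey the same bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Consider the mirabolic Eisenstein series
\[
E_i(b)=|b|^{z_i}\int_{F^\times\bs\Aa^\times}\sum_{0\ne\xi\in F^n}\beta_i(t\xi b)|t|_{\Aa}^{nz_i}\dd^\times t .
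\]
They continue to $z_i\ne0,1$ as functions of moderate growth on $[PG_1]$. Insert $E_1(b)E_2(c)$ into \eqref{period}. The integral converges by Lemma \ref{decay}. Exchanging $b$ and $c$ shows that it has the symmetry asserted in the theorem. It remains to identify it with a fixed multiple of $\mc C$.

Let $f$ be defined like $\mc P_s\Phi$, with $E_2(c)$ inserted. It is a cuspidal Schwartz function, so $f=\sum_\sigma f_\sigma$ converges absolutely in the Schwartz space. We may therefore integrate it term by term against $E_1(b)|hb^{-1}|^{w-1/2}$.

Let $\varphi=\otimes\varphi_v\in\sigma$ be normalized through its ordinary Whittaker function. The integrals of Jacquet--Shalika \cite{JS90,JS81} and Bump--Friedberg \cite{BF} give
\begin{align*}
\int_{[PG_1]}\overline{W_\varphi(c^\Delta)}E_2(c)\dd c&\doteq L^S(z_2,\tilde\sigma,\wedge^2)\prod_{v\in S}J_v(z_2,\bar\varphi_v),\\
\int_{Z(\Aa)\bs[M]}\varphi(\diag(h,b))E_1(b)|hb^{-1}|^{w-\frac12}\dd h\dd b&\doteq L^S(w,\sigma)L^S(z_1,\sigma,\wedge^2)\prod_{v\in S}Z_v(w,z_1,\varphi_v),\\
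\IP{\varphi,\varphi}&\doteq L^S(1,\sigma,\operatorname{Ad})\prod_{v\in S}\IP{\varphi_v,\varphi_v}.
\end{align*}
Here $J_v$ and $Z_v$ are the local zeta integrals formed with $\beta_{2,v}$ and $\beta_{1,v}$, and the local inner product is that of the Kirillov model. The sign $\doteq$ denotes equality up to constants depending only on $S$ and the measures.

For large $\Ree s$, we unfold $\IP{f,\varphi}$ by \eqref{Four} exactly as in Proposition \ref{RS}. The integral over $[PG_1]$ converges because $\varphi$ is cuspidal. The role of $\overline{\mc W_\varphi(g)}$ is now played by the first integral above, applied to $R(g)\varphi$. This is an $(N_2,\bar\psi)$-equivariant Hecke eigenfunction of $g$, so \eqref{lb} again produces $L^S(s,\Pi\times\tilde\sigma)$. Summing over a factorizable orthonormal basis gives the term of $\mc C$ indexed by $\sigma$, with
\begin{equation}\label{Hv}
H_v(\sigma_v)=\sum_{\varphi_v\in\mc B(\sigma_v)}Z_v(w,z_1,\varphi_v)\int_{N_2\bs G_2}W_{\Phi_v}(g)\,J_v\bigl(z_2,\overline{\sigma_v(g)\varphi_v}\bigr)|g|^{s-\frac12}\dd g .
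\end{equation}
We have used that $W_\Phi$ factors over all places, by \cite{CFGoK}. Each term is the period of $f_\sigma$, and this provides its continuation to all $s,w$ and $z_i\neq0,1$.
\end{proof}

\section{Conclusion}\label{concl}

We return to a division algebra. The vector obtained by applying $\omega_{23}$ to $\Phi^{\mf q,\mf l}$ is $(\check\Phi)^{\mf l,\mf q}$. Theorem \ref{level} therefore follows from Theorem \ref{main}, Lemmas \ref{atl} and \ref{atq}, and Proposition \ref{degprop}.

\subsection{Proof of Corollary \ref{asymp}}
Take $\mf l=1$ in Theorem \ref{level}. By Lemma \ref{atl},
\[
\mc M(1,\mf q;\check\Phi)\ll(N\mf q)^{-\delta_n+\epsilon}\int|m(\sigma;\check\Phi)|\dd\sigma ,
\]
and the integral is finite by Proposition \ref{expansion}. The term $\mc D(\Phi^{\mf q,1})$ is absorbed, since $\delta_n\le n^2/2$. The main term is $\mc D(\check\Phi)$, which is evaluated by \eqref{Dell}, \eqref{Beuler} and \eqref{Bv}. \qed

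\subsection{Proof of Corollary \ref{nonvan}}
It suffices to find one $\sigma$ for each non-empty $\Sigma$, because we can add a further, varying, place to $\Sigma$. A supercuspidal representation has symplectic parameter exactly when it has a Shalika model \cite{JNQ}. Let $A$ have invariants $\pm1/n$ at two finite places where $\Pi$ is unramified, and be split elsewhere. Then $\Pi_A$ is cuspidal. Let $S_0$ contain the archimedean places and those where $A$, $\psi$ or $\Pi$ ramifies.

\emph{The main term.} By \eqref{Four} and Lemma \ref{factor}, there is $\Phi_0$, unramified outside $S_0$, with $W_{\Phi_0}(1)\ne0$. Apply \S\ref{kir} at $S_0$, with non-negative $f_1,f_2$ concentrated near $1$ and $(0,1)$, and put $\Phi_2=U(f_1)\Phi_1$. Then $B_{S_0}(\alpha,\Phi_2)$ is entire and non-zero at $\alpha=1$. Hence $\ell(\Phi_2)\ne0$.

By \eqref{Beuler}, replacing the spherical vector at $v\notin S_0$ by $W$ multiplies $\ell$ by the value $\ell_v(W)$ of $B_v(\alpha,W)/B_v(\alpha,W_3)$ at $\alpha=1$. This value is finite since $\ell(\Phi_2)\ne0$. Put $\ell_v'=\ell_v\circ R(\omega_{13})$. At $v\in\Sigma$ we take the vector $W_v$ of Lemma \ref{sc} for $\tau_v$, so that $\ell_v(W_v)\neq0$. We must prevent the two terms of \eqref{Dell} from cancelling, and we distinguish two cases.

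Suppose that $\ell'_{v_0}\ne\ell_{v_0}$ for some $v_0\notin S_0$, and put $S_1=S_0\cup\{v_0\}$. Both functionals equal $1$ on $W_3$, so they are linearly independent. At $v_0$ we choose a vector with $\ell_{v_0}=1$ and $\ell_{v_0}'=0$. Only the first term of \eqref{Dell} survives.

Otherwise put $S_1=S_0$, and replace $\Phi_2$ by $R(u_{13}(x))\Phi_2$ with $x\in A_{S_0}^\times$. This does not change $\ell(\Phi_2)$. From
\[
\begin{pmatrix}0&1\\1&x\end{pmatrix}=\begin{pmatrix}-x^{-1}&1\\0&x\end{pmatrix}\begin{pmatrix}1&0\\x^{-1}&1\end{pmatrix}
\]
we get $\ell(R(\omega_{13}u_{13}(x))\Phi_2)=\ell(R(u_{31}(x^{-1}))\Phi_2)$. This tends to $\ell(\Phi_2)$ as $x^{-1}\to0$. So \eqref{Dell} tends to $2\ell(\Phi_2)\prod_{v\in\Sigma}\ell_v(W_v)\ne0$. Note that $u_{13}(x)$ commutes with $U(f_1)$ and preserves the support of $W_{\Phi_1}$ on $G_2$.

In both cases we obtain $\Phi$ with $\mc D(\check\Phi)\ne0$. By Corollary \ref{asymp}, for large $N\mf q$ there is $\sigma$ with $m(\sigma;\Phi^{\mf q,1})\ne0$.

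\emph{The representation.} By Lemma \ref{sc}, $\sigma$ is cuspidal and $\sigma_v\simeq\tau_v$ for $v\in\Sigma$. Its transfer to $\GL(2n)$ has a supercuspidal component, so it is cuspidal. Since $\mc W_\varphi\ne0$ for some $\varphi\in\sigma$, almost all components have Shalika models, and the transfer is self-dual. If it were of orthogonal type, all its local parameters would be orthogonal \cite[Theorems 1.4.2 and 1.5.3]{Art13}. But the parameter of $\tau_v$ is irreducible and symplectic. Hence the exterior square $L$-function has a pole at $1$.

\emph{The central values.} We have $\Phi^{\mf q,1}=U(f_1)\Phi_3$, where $W_{\Phi_3}$ is compactly supported modulo $N_2$ on $G_2(F_{S_0})$. Thus
\[
0\neq m(\sigma;\Phi^{\mf q,1})=\mc Z\bigl(\tfrac12,U(f_1)(\mc P\Phi_3)_\sigma\bigr).
\]
For any smooth $\varphi\in\sigma$, the quotients
\[
\IP{\mc P_s\Phi_3,\varphi}/L^{S_0}(s,\Pi\times\sigma)\quad\text{and}\quad\mc Z(w,U(f_1)\varphi)/L^{S_0}(w,\sigma)
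\]
are entire. This follows from Proposition \ref{RS}, using compact support at $S_0$, and uniqueness of Shalika models together with Lemma \ref{divis} at the other ramified places. So neither partial $L$-function vanishes at $\frac12$. Local factors have no zeros, and the corollary follows. \qed

\begin{rmk}\label{nonempty}
The same argument produces non-zero terms in Theorem \ref{split}. Take $\Sigma=\{v_1,v_2\}$. At $v_2$ use $g\mapsto W(g^*)$, where $W$ is given by Lemma \ref{sc} for $\tilde\Pi$. We still have $\ell_{v_2}\ne0$, so we obtain a symplectic $\sigma$ with $m(\sigma;\Phi^{\mf q,1})\ne0$. Translation by $\omega_{12}$ does not change this value. It yields a vector $\Phi'$ that is cuspidal at $v_1$ and for which $\check\Phi'$ is cuspidal at $v_2$.

Now use the same two local vectors for the split algebra, and consider the term of $\mc C$ indexed by the transfer of $\sigma$. Its residue at $z_1=z_2=1$ is $\hat\beta_1(0)\hat\beta_2(0)$ times a non-zero constant times the analogue of $m$. That analogue is formed with the Shalika period, which is non-zero by \cite{JS90}. By uniqueness of Shalika models, its factors at $v_1$ and $v_2$ are proportional to those just shown to be non-zero. At any other place, a vector of small support as in \eqref{bump} has non-zero projection to $\sigma_v$, and a suitable $G_2$-translate of it gives a non-zero factor.
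\end{rmk}

\end{document}
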